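\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{claim}[equation]{Claim}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Qhi}{Q_{\mathrm{hi}}}
\newcommand{\Qlo}{Q_{\mathrm{lo}}}
\newcommand{\Qins}{Q_{\mathrm{ins}}}
\newcommand{\Qfree}{Q_{\mathrm{free}}}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\wdeg}{wdeg}
\DeclareMathOperator{\List}{List}

\title{Square-Root Soundness for the Line-Point Test\\ in Large Characteristic}
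\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The line-point test compares a function $f\colon\F_q^m\to\F_q$ with a degree-$d$ polynomial supplied for a random line. We prove that if the test accepts with probability $\eps$, then $f$ agrees with a single degree-$d$ polynomial on an $\eps-O(\sqrt{d/q}+1/p)$ fraction of all points, where $p$ is the characteristic. So over prime fields, and whenever $p^2\ge q/d$, the test is sound down to a constant multiple of the Johnson bound. Harsha, Kumar, Saptharishi and Sudan proved such a statement with loss $(d/q)^{\theta}$ for a small $\theta>0$. Dao, Kominers, Thaler and Zheng reached the exponent $1/3$, which is optimal when all finite fields are allowed. Our exponent $1/2$ cannot be increased, even over prime fields. The bound is a special case of one that depends on the characteristic and is always $O((d/q)^{1/3})$.

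The main new step is in two variables. We interpolate a polynomial whose degree exceeds the field size, and show that its repeated factors confine the values of the line polynomials at each point to a short list. We then lift the bivariate result to every dimension with only a constant-factor loss.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the line-point low-degree test in the high-error regime, and ask how its soundness depends on the characteristic of the field.

Let $\F=\F_q$ have characteristic $p$, let $m\ge2$, and let $1\le d<q$. Throughout, ``degree-$d$'' means of total degree at most $d$. The test is given a \emph{points table} $f\colon\F^m\to\F$ and a \emph{lines table} $P$, which assigns a degree-$d$ polynomial $P_\ell$ to each line $\ell$. It picks a uniform line $\ell$ and a uniform point $\va\in\ell$, and accepts if $P_\ell(\va)=f(\va)$. Let $\acc(f,P)$ be the acceptance probability, and let $\agr(f)$ be the largest fraction of points on which $f$ agrees with an $m$-variate degree-$d$ polynomial. The test has \emph{loss} $\lambda$ if $\agr(f)\ge\acc(f,P)-\lambda$ for all tables. It has \emph{threshold} $\lambda$ if $\acc(f,P)\ge\lambda$ implies $\agr(f)=\Omega(\acc(f,P))$. Loss $\lambda$ gives threshold $2\lambda$.

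The test is due to Rubinfeld and Sudan~\cite{RS96} and is a component of the PCP theorem~\cite{ALMSS}. For acceptance probability close to $1$, it was analysed over fields of size $O(d)$ by Polishchuk and Spielman~\cite{PS} and Friedl and Sudan~\cite{FS}. Arora and Sudan~\cite{AS} handled small acceptance probabilities when $q=\Omega(d^4)$, and Raz and Safra~\cite{RazS} did so with planes in place of lines. Sharp thresholds are now known for tests that compare two cubes or two planes~\cite{MZ,BR}.

For lines, Harsha, Kumar, Saptharishi and Sudan~\cite{HKSS} proved loss $(d/q)^{\theta}$ for a small constant $\theta>0$, and left the optimization of $\theta$ open. The best result we know of is by Dao, Kominers, Thaler and Zheng~\cite{DKTZ}. They prove threshold $O((d/q)^{1/3})$, and show that $1/3$ is the largest exponent valid over all finite fields. We know of no earlier result with a larger exponent over prime fields.

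We show that the cube-root barrier is confined to small characteristic. If $p^2\ge q/d$, then both the loss and the threshold are $O(\sqrt{d/q})$ (Corollary~\ref{cor:main}). In particular, prime fields of size $O(d/\eps^2)$ suffice at acceptance probability $\eps$, where the cube-root bound asks for size $d/\eps^3$.

\subsection{Technical contributions}

The analyses in~\cite{AS,HKSS} treat a constant number of variables first. In the bivariate case they construct an \emph{explainer}: a polynomial $B(x,y,z)$ that vanishes on the graphs of many $P_\ell$. Its degree needs to be below about $\eps q$. Direct interpolation through the graph of $f$ gives degree about $(dq^2)^{1/3}$, which is small enough only above the cube-root threshold.

We construct the explainer in two rounds. The first round shows that, at a typical point, the line polynomials take only a few different values. This replaces agreement $\eps$ with $f$ by agreement $1/2$ with a table of short lists. The second round turns the lists into an explainer of degree $O(\sqrt{dq})$. The first round is the main contribution of this paper, and it is where the characteristic enters the bound.

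Several ingredients are borrowed. Interpolation with multiplicities is due to Guruswami and Sudan~\cite{GS}. Our interpolant was suggested by the hidden-derivative method of Brakensiek, Chen, Putterman, Zhang and Zheng~\cite{BCPZZ} and by Lewko's use of a slope variable in incidence geometry~\cite{Lew}; see also~\cite{PSTX}. We replace the slope variable by $(y^q-y)/(x^q-x)$, in the spirit of Stepanov's method~\cite{Ste}. The dichotomy between repeated factors and few points of high multiplicity goes back to Dyson's lemma~\cite{Dys}. The second round is the degree reduction of Guth and Katz~\cite{GK}, and similar sampling arguments have been applied to this test in~\cite{DKTZ,HKKSS}. The step from an explainer to a global polynomial uses the pencil argument of~\cite{HKSS}.

Our lifting to $m$ variables uses the corrected function of~\cite{HKSS}, which derives from Sudan, Trevisan and Vadhan~\cite{STV}. We choose its advice differently, and this keeps the exponent intact.

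\subsection{Our results}

We will use the low-error analysis of the test as a black box.

\begin{theorem}[{\cite{FS}, as stated in \cite[Theorem 1.2]{HKSS}}]\label{thm:FS}
There is a constant $C$ such that the following holds whenever $q>Cd$. If $\acc(f,P)\ge1-\delta$ with $0<\delta<0.01$, then $\agr(f)\ge1-4\delta$.
\end{theorem}

Our bounds are in terms of
\begin{equation}\label{eq:eps0}
\eps_0:=\min_{r\in\{1,p,p^2,\dots\}}\left(\sqrt{\frac{rd}{q}}+\frac1{pr}\right).
\end{equation}
The \emph{weight} of a set of lines is the probability that the test picks a line from the set and accepts. A line $\ell$ is \emph{$\tau$-explained} if $P_\ell$ is the restriction of a degree-$d$ polynomial that agrees with $f$ on at least a $\tau$ fraction of $\F^m$. All constants below are absolute.

\begin{lemma}[Main technical lemma]\label{lem:main}
There are constants $c,C>0$ such that the following holds for all tables $f,P$ when $m=2$ and $\eps_0\le c$. There are lists $\Lambda(\va)\subseteq\F$ for $\va\in\F^2$, each of size at most $C\eps_0q/d$, such that every line $\ell$ outside a set of weight $C\eps_0$ has at least $q/2$ points $\va$ with $P_\ell(\va)\in\Lambda(\va)$.
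\end{lemma}

From the lemma we derive a list-decoding statement in the plane.

\begin{theorem}[Bivariate low-degree test]\label{thm:bi}
There is a constant $C_2$ such that, for $m=2$, all tables $f,P$ and every $\tau\ge\eps_0$, the lines that are not $\tau$-explained have weight at most $C_2\tau$.
\end{theorem}

The same statement holds in every dimension.

\begin{theorem}[Multivariate low-degree test]\label{thm:multi}
There is a constant $C$ such that the following hold for every finite field $\F_q$, all $m\ge2$ and $1\le d<q$, and all tables $f,P$.
\begin{enumerate}
\item For every $\tau\ge\eps_0$, the lines that are not $\tau$-explained have weight at most $C\tau$.
\item $\agr(f)\ge\acc(f,P)-C\eps_0$.
\end{enumerate}
\end{theorem}

Taking $r=1$ in \eqref{eq:eps0} gives the bound announced above.

\begin{corollary}\label{cor:main}
The test has loss $O(\sqrt{d/q}+1/p)$. The loss is $O(\sqrt{d/q})$ whenever $p^2\ge q/d$, and in particular for every $d$ when $q=p$ or $q=p^2$.
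\end{corollary}

For a general field, choose $r$ with $r^3\le q/d<(pr)^3$. Then
\[
\eps_0\le\Big(\frac dq\Big)^{1/3}\left[\Big(\frac{r^3}{q/d}\Big)^{1/6}+\Big(\frac{q/d}{(pr)^3}\Big)^{1/3}\right]\le2\Big(\frac dq\Big)^{1/3}.
\]
So Theorem~\ref{thm:multi} recovers the cube-root threshold of~\cite{DKTZ} over every field. It improves on that threshold by more than a constant factor unless $q/d$ is within a constant factor of a power of $p^3$. When $p$ is fixed, $q/d$ is always this close to such a power, and we get no improvement.

Two simple examples show that the exponent in Corollary~\ref{cor:main} is best possible.

\begin{proposition}\label{prop:lower}
\begin{enumerate}
\item For all $q\ge12$, $m\ge2$ and $1\le d\le q/4$, there are tables with $\agr(f)\le\acc(f,P)-1/(7\sqrt q)$.
\item For $q=p^2$, $m=2$ and $d=1$, there are tables with $\acc(f,P)\ge1/\sqrt q$ and $\agr(f)\le2/q$.
\end{enumerate}
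\end{proposition}

Thus for constant $d$ and large $q$, the optimal loss over $\F_p$ and $\F_{p^2}$ is $\Theta(q^{-1/2})$. We do not know whether the factor $\sqrt d$ is needed over prime fields as $d$ grows. Nor do we know whether the threshold over prime fields can be smaller than the loss.

\subsection{Proof overview}

\subsubsection{Bivariate low-degree tests}

Suppose that $q$ is prime and that $\eps$ is a large multiple of $\sqrt{d/q}$. Let $M$ be a small multiple of $\sqrt{q/d}$, and let $A=M/16$. The graph of each $P_\ell$ is a curve in $\F^3$.

\begin{enumerate}
\item \textbf{Interpolate.} We look for
\[
Q=\sum_{i=0}^{A}(x^q-x)^i(y^q-y)^{A-i}H_i(x,y,z),
\]
where each $H_i$ has $(1,1,d)$-degree at most $q/2$. Such a $Q$ vanishes to order $A$ on every line $\{\va\}\times\F$. We ask for order $A+M$ at each point $(\va,f(\va))$. The high degree of $Q$ costs nothing, because on any curve it is paid for by the $qA$ automatic zeros. In exchange we have $A+1$ times as many unknowns.
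\item \textbf{Find repeated factors.} Counting zeros shows that $Q$ vanishes to order about $M$ in $z$ along every curve with large agreement. By a resultant bound, few curves can do this without lying on a factor of $Q$ of multiplicity more than $A$.
\item \textbf{Read off short lists.} At a typical point $\va$, the order of $Q$ on $\{\va\}\times\F$ is exactly $A$. A factor of multiplicity more than $A$ cannot vanish on this line. These factors have total $z$-degree $O(\sqrt{q/d})$, so their roots above $\va$ form a short list.
\item \textbf{Find an explainer and factor it.} Short lists force the curves to meet often. Hence a polynomial of degree $O(\sqrt{dq})$ through a random sample of curves contains a constant fraction of them. Newton iteration shows that most of these lie on factors $z-F(x,y)$.
\end{enumerate}

\paragraph{Inseparable factors.} Over an extension field, a factor that is a polynomial in $z^p$ vanishes to order $p$ in $z$ without being repeated. We test such a factor against the vector field $(x-x^q)\partial_x+(y-y^q)\partial_y$, which is tangent to every line defined over $\F$. If the factor is not invariant, a second resultant bound applies. If it is invariant, then by Euler's identity its multiplicities jump in steps of $p$, and a curve has room for only $O(q/p)$ jumps. This is the source of the term $1/p$.

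\subsubsection{Bootstrapping to higher dimensions}

To extend a given $P_{\ell_0}$ to $\F^m$, we use as advice a typical point $\va\in\ell_0$ and the value $P_{\ell_0}(\va)$. We do not require this value to equal $f(\va)$. The advice point therefore ranges over a set of constant density, and the events that define a good advice point need only fail with small constant probability. The corrected function then passes the test with probability above $0.99$, and Theorem~\ref{thm:FS} applies.

\subsection{Organisation of the paper}

Section~\ref{sec:prelim} collects notation and standard facts. Section~\ref{sec:lists} proves Lemma~\ref{lem:main}, Section~\ref{sec:bi} proves Theorem~\ref{thm:bi}, and Section~\ref{sec:lift} proves Theorem~\ref{thm:multi}. The sampling argument and the two examples are in the appendices.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
\begin{enumerate}\itemsep0pt
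\item For a polynomial $F$ on an affine subspace $V$, let $\agr_V(F)$ be the fraction of $V$ on which $F=f$. Let $\List_\tau(V)$ be the set of degree-$d$ polynomials on $V$ with $\agr_V(F)\ge\tau$.
\item We write $\wdeg$ for the $(1,1,d)$-weighted degree on $\F[x,y,z]$. At least $D^3/(6d)$ monomials have $\wdeg\le D$, since the unit cubes at their exponent vectors cover a simplex of that volume.
\item $R_x,R_y,R_z$ are partial derivatives. The Hasse derivative $\partial_z^{(i)}R$ is the coefficient of $\xi^i$ in $R(x,y,z+\xi)$.
\end{enumerate}
Note that $\eps_0\ge\sqrt{d/q}\ge1/\sqrt q$. Theorems~\ref{thm:bi} and~\ref{thm:multi} are trivial unless $\eps_0$ and $\tau$ are below a small constant of our choice. We assume they are, so $q/d$ exceeds any constant we need.

\subsection*{Standard facts}

\begin{lemma}[Polynomial identity lemma with multiplicities~\cite{DKSS}]\label{lem:SZ}
The multiplicities of a non-zero $n$-variate polynomial of degree $D$ at the points of $\F^n$ sum to at most $Dq^{n-1}$.
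\end{lemma}

\begin{lemma}[Johnson bound]\label{lem:johnson}
If $2\sqrt{d/q}\le\tau\le1$, then $|\List_\tau(V)|\le2/\tau$, and the agreements of the members of $\List_\tau(V)$ sum to at most $2$.
\end{lemma}
\begin{proof}
By inclusion-exclusion, the agreements of $t$ distinct polynomials sum to at most $1+\binom t2d/q$. This is less than $2$ for $t\le\lfloor2/\tau\rfloor+1$. So the list cannot have $\lfloor2/\tau\rfloor+1$ members, and both claims follow.
\end{proof}

\begin{lemma}[Sampling by lines]\label{lem:sample}
If $S\subseteq\F^n$ has density $\alpha>0$ and $\ell$ is a uniform line, then $|S\cap\ell|/q$ has mean $\alpha$ and variance at most $\alpha/q$. In particular, it is at most $\alpha/2$ with probability at most $4/(\alpha q)$.
\end{lemma}
\begin{proof}
Two distinct points of a random line form a uniform pair of distinct points, so their indicators are not positively correlated. The last claim is Chebyshev's inequality.
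\end{proof}

\begin{lemma}[Newton iteration]\label{lem:newton}
Let $R\in\F[x_1,\dots,x_n,z]$ satisfy $R(\va,v)=0$ and $R_z(\va,v)\ne0$. Then there is exactly one power series $\phi$ centred at $\va$, with constant term $v$, such that $R(x_1,\dots,x_n,\phi)=0$.
\end{lemma}

\subsection*{Curves and resultants}

Let $m=2$. An \emph{agreement point} of $\ell$ is a point $\va\in\ell$ with $P_\ell(\va)=f(\va)$. Let $k_\ell$ be the number of these, and put $k(\cM)=\sum_{\ell\in\cM}k_\ell$. The weight of $\cM$ is $k(\cM)/(q^3+q^2)$.

Each of the $q^2$ non-vertical lines has an equation $y=s_\ell x+c_\ell$, and we regard $P_\ell$ as an element of $\F[x]$. Put
\[
u_\ell=y-s_\ell x-c_\ell,\qquad\zeta_\ell=z-P_\ell(x),
\]
and let $\Gamma_\ell$ be the curve $u_\ell=\zeta_\ell=0$. Let $\K=\F(x)$. Every $R\in\K[y,z]$ has a unique expansion
\[
R=\sum_{j,i}R^\ell_{j,i}\,u_\ell^{\,j}\,\zeta_\ell^{\,i},\qquad R^\ell_{j,i}\in\K.
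\]
If $R\in\F[x,y,z]$, each $R^\ell_{j,i}$ is a polynomial in $x$ of degree at most $\wdeg R$. We say that $R$ \emph{vanishes on $\Gamma_\ell$} if $R^\ell_{0,0}=0$.

By Gauss's lemma, an irreducible $R\in\F[x,y,z]$ that involves $z$ is irreducible in $\K[y,z]$, and divides the same elements of $\F[x,y,z]$ in both rings. As $\F$ is perfect, $R$ has a non-zero partial derivative.

\begin{lemma}[B\'ezout bound]\label{lem:bezout}
Let $R,S\in\K[y,z]$ be non-zero and coprime, with $y$-degrees at most $n_y$ and $z$-degrees at most $n_z$. Let $\mu\ge1$ and $J_\ell\ge0$ be integers such that $R,S\in\langle u_\ell^{J_\ell},\zeta_\ell^{\mu}\rangle$ for each non-vertical line $\ell$. Then $\mu\sum_\ell J_\ell\le2n_yn_z$.
\end{lemma}
\begin{proof}
Let $n=\deg_zR+\deg_zS$, and consider a line with $J_\ell>0$. Then $n\ge\mu$, since otherwise $u_\ell$ would divide both polynomials. The resultant with respect to $z$ is the determinant of the $n\times n$ matrix of the map $(U,V)\mapsto UR+VS$. It is a non-zero element of $\K[y]$ of degree at most $2n_yn_z$. Write the target space in the basis $1,\zeta_\ell,\dots,\zeta_\ell^{n-1}$, which does not change the determinant. The first $\mu$ rows are then divisible by $u_\ell^{J_\ell}$. So $u_\ell^{\mu J_\ell}$ divides the resultant, and the $u_\ell$ are pairwise coprime in $\K[y]$.
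\end{proof}

\section{From local agreement to short lists of values}\label{sec:lists}

This section proves Lemma~\ref{lem:main}. Fix an $r$ attaining the minimum in \eqref{eq:eps0}, and put $\sigma=\sqrt{rd/q}$ and $r'=pr$, so that $\eps_0=\sigma+1/r'$. Since $\sigma$ is small, we can choose a multiple $M$ of $16$ with
\[
\frac1{80\sigma}\le M\le\frac1{40\sigma}.
\]
Put $A=\lfloor M/(16r)\rfloor$ and $\Delta=qA+q/2$. Then $\Delta\le qM$.

Call a set $\cM$ of lines \emph{negligible} if $k(\cM)=O(\eps_0q^3)$. Because $\sigma^2\ge1/q$, each of $q^3/M$, $q^2M$ and $q^3/r'$ is $O(\eps_0q^3)$.

For a non-zero $R\in\F[x,y,z]$ and $\va=(a_1,a_2)\in\F^2$, define two multiplicities:
\begin{align*}
\alpha_\va(R)&=\max\{n: R\in\langle x-a_1,\,y-a_2\rangle^n\},\\
\beta_\va(R)&=\max\{n: R\in\langle x-a_1,\,y-a_2,\,z-f(\va)\rangle^n\}.
\end{align*}
Both are additive over products.

\subsection{The interpolating polynomial}

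\begin{lemma}\label{lem:interp}
There are non-zero polynomials $Q\in\F[x,y,z]$ and $E\in\F[x,y]$, with $\wdeg Q\le\Delta$, $\deg_zQ\le q/(2d)$ and $\deg E\le q/2$, such that for every $\va\in\F^2$:
\begin{itemize}\itemsep0pt
\item $\alpha_\va(Q)\ge A$, with equality if $E(\va)\neq0$;
\item $\beta_\va(Q)\ge A+M$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $Q=\sum_{i=0}^A(x^q-x)^i(y^q-y)^{A-i}H_i$, where the $H_i$ are unknown polynomials with $\wdeg H_i\le q/2$. The degree bounds on $Q$ are immediate. The number of unknown coefficients is at least
\[
(A+1)\frac{q^3}{48d}>\frac{Mq^3}{768\,rd}=\frac{Mq^2}{768\,\sigma^2}\ge2M^3q^2 .
\]
Fix $\va$ and put $X=x-a_1$, $Y=y-a_2$, $W=z-f(\va)$. Then $x^q-x=X^q-X$ and $y^q-y=Y^q-Y$, so $Q\in\langle X,Y\rangle^A$. To get $\beta_\va(Q)\ge A+M$, it is enough to cancel the monomials $X^iY^jW^h$ with $A\le i+j<A+M$ and $h<M$. These are at most $(A+M)M^2\le2M^3$ homogeneous linear conditions. So the conditions at all $q^2$ points have a solution in which some $H_i$ is non-zero.

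Let $E$ be a non-zero coefficient of this $H_i$, viewed as a polynomial in $z$. The part of $Q$ of degree $A$ in $X,Y$ is $(-1)^A\sum_iX^iY^{A-i}H_i(\va,z)$, which is non-zero when $E(\va)\ne0$. Such points exist because $\deg E<q$. In particular $Q\neq0$.
\end{proof}

The next lemma converts multiplicities at points into vanishing along curves.

\begin{lemma}\label{lem:zeros}
Let $R\in\F[x,y,z]$, let $\ell$ be non-vertical, and let $T$ be a set of agreement points of $\ell$. If $R^\ell_{j,i}\ne0$, then
\[
\sum_{\va\in\ell\setminus T}\alpha_\va(R)+\sum_{\va\in T}\big(\beta_\va(R)-i\big)\le\wdeg R+jq .
\]
\end{lemma}
\begin{proof}
For $\va\in\ell$ we have $\langle x-a_1,y-a_2\rangle=\langle x-a_1,u_\ell\rangle$. So $R^\ell_{j,i}$ vanishes at $a_1$ to order at least $\alpha_\va(R)-j$. For $\va\in T$ we have $\langle x-a_1,y-a_2,z-f(\va)\rangle=\langle x-a_1,u_\ell,\zeta_\ell\rangle$, and the order is at least $\beta_\va(R)-i-j$. The orders at the $q$ points sum to at most $\wdeg R$.
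\end{proof}

\subsection{Proof of the main technical lemma}

Take $Q$ and $E$ from Lemma~\ref{lem:interp}. Call a line \emph{active} if it is non-vertical, $k_\ell\ge q/M$, and $u_\ell$ divides neither $Q$ nor $E$. The other lines are negligible, as their $k_\ell$ sum to at most $q^2+q^3/M+q(\Delta+q/2)$.

For an active line $\ell$ and a non-zero $R\in\K[y,z]$, define
\[
v_\ell(R)=\min\big\{\,i+jq/k_\ell\;:\;R^\ell_{j,i}\ne0\,\big\}.
\]
This is a weighted order of vanishing, so $v_\ell(RS)=v_\ell(R)+v_\ell(S)$. It is positive exactly when $R$ vanishes on $\Gamma_\ell$. Apply Lemma~\ref{lem:zeros} to $Q$, with $T$ the set of all agreement points. If $Q^\ell_{j,i}\neq0$, it gives $qA+k_\ell(M-i)\le\Delta+jq$. Hence
\begin{equation}\label{eq:val}
v_\ell(Q)\ge M-\frac q{2k_\ell}\ge\frac M2\qquad\text{for every active line }\ell.
\end{equation}

For an irreducible factor $R$ of $Q$ that involves $z$, let $e_R$ be its multiplicity in $Q$. Let $\iota_R$ be the largest power of $p$ such that $R\in\F[x,y,z^{\iota_R}]$. Write $Q=\Qfree\Qhi\Qlo\Qins$, where $\Qfree\in\F[x,y]$ and the powers $R^{e_R}$ are distributed as follows:
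\begin{itemize}\itemsep0pt
\item to $\Qhi$, if $\iota_R\le r$ and $e_R\iota_R>M/16$;
\item to $\Qlo$, if $\iota_R\le r$ and $e_R\iota_R\le M/16$;
\item to $\Qins$, if $\iota_R\ge r'$.
\end{itemize}
Over a prime field $\Qins=1$, since $\deg_zQ<p$. The lemma follows from three claims.

\begin{claim}\label{clm:hi}
If $E(\va)\ne0$, then $\Qhi(\va,z)$ is non-zero and has at most $640\,\sigma q/d$ distinct roots.
\end{claim}

\begin{claim}\label{clm:lo}
The active lines with $v_\ell(\Qlo)\ge M/4$ are negligible.
\end{claim}

\begin{claim}\label{clm:ins}
The active lines with $v_\ell(\Qins)\ge M/4$ are negligible.
\end{claim}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $\Lambda(\va)$ be the set of roots of $\Qhi(\va,z)$ in $\F$ if $E(\va)\ne0$, and the empty set otherwise. Claim~\ref{clm:hi} bounds its size. Consider an active line outside the two negligible sets above. Since $u_\ell\nmid Q$, we have $v_\ell(\Qfree)=0$. So \eqref{eq:val} forces $v_\ell(\Qhi)>0$, that is, $\Qhi$ vanishes on $\Gamma_\ell$. Therefore $P_\ell(\va)\in\Lambda(\va)$ for all $\va\in\ell$ with $E(\va)\ne0$. Since $u_\ell\nmid E$, there are at least $q/2$ such points.
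\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:hi}]
Each irreducible factor $R$ of $\Qhi$ has $e_R>M/(16r)\ge A$. On the other hand, $e_R\,\alpha_\va(R)\le\alpha_\va(Q)=A$. So $\alpha_\va(R)=0$, which means $R(\va,z)\ne0$. As $R(\va,z)$ is a polynomial in $z^{\iota_R}$, it has at most $\deg_zR/\iota_R\le16e_R\deg_zR/M$ distinct roots. Summing over $R$ gives at most $16\deg_zQ/M\le640\,\sigma q/d$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:lo}]
We may assume $\Qlo\neq1$. Put $\mu=M/16$. Let $R$ be an irreducible factor of $\Qlo$, write $e=e_R$ and $\iota=\iota_R$, and let $\Qlo=R^eH$. By the maximality of $\iota$,
\[
R(x,y,z+\xi)\equiv R+\xi^\iota R_1\pmod{\xi^{2\iota}},
\]
where $R_1$ is non-zero and has smaller $z$-degree than $R$. Hence $\partial_z^{(e\iota)}\Qlo\equiv R_1^eH\not\equiv0\pmod R$, and $e\iota\le\mu$. So the combinations
\[
S=\sum_{i=1}^{\mu}\gamma_i\,\partial_z^{(i)}\Qlo\qquad(\gamma_i\in\K)
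\]
that are divisible by $R$ correspond to a proper subspace of $\K^\mu$. Since $\K$ is infinite, some such $S$ is coprime to $\Qlo$.

The operator $\partial_z^{(i)}$ lowers $v_\ell$ by at most $i$. So for each line in the claim, both $v_\ell(\Qlo)$ and $v_\ell(S)$ are at least $2\mu$. Both polynomials then lie in $\langle u_\ell^{J_\ell},\zeta_\ell^\mu\rangle$ with $J_\ell=\lceil\mu k_\ell/q\rceil$. Lemma~\ref{lem:bezout}, with $n_y=\Delta$ and $n_z=q$, gives $\mu^2\sum_\ell k_\ell/q\le2\Delta q$. Thus $\sum_\ell k_\ell\le512\,q^3/M$.
\end{proof}

\subsection{Inseparable factors (proof of Claim~\ref{clm:ins})}

In this subsection $R$ ranges over the irreducible factors of $\Qins$. Let $o_\ell(R)$ be the least $j$ with $R^\ell_{j,0}\ne0$. It exists because $\zeta_\ell\nmid R$. Since $R\in\F[x,y,z^{r'}]=\F[x,u_\ell,\zeta_\ell^{r'}]$, we have
\begin{equation}\label{eq:order}
R\in\langle u_\ell^{\,o_\ell(R)},\zeta_\ell^{r'}\rangle\qquad\text{and}\qquad v_\ell(R)\le o_\ell(R)\,q/k_\ell .
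\end{equation}

Let $\Phi\colon\F[x,y,z]\to\F[x,y,z,t]$ be the substitution
\[
x\mapsto x+t(x-x^q),\qquad y\mapsto y+t(y-y^q),\qquad z\mapsto z,
\]
and write $\Phi(S)=\sum_jt^j\,\cD_jS$. The operator $\cD_j$ raises the $y$-degree by at most $jq$ and does not raise the $z$-degree. We have $\Phi(u_\ell)=u_\ell+t(u_\ell-u_\ell^q)$. Also $\Phi(\zeta_\ell)\equiv\zeta_\ell\pmod t$, so $\Phi(\zeta_\ell^{r'})\equiv\zeta_\ell^{r'}\pmod{t^{r'}}$. Hence, for $j<r'$, the operator $\cD_j$ maps every ideal $\langle u_\ell^{\,o},\zeta_\ell^{r'}\rangle$ of $\F[x,y,z]$ into itself.

Call $R$ \emph{invariant} if $R$ divides $\cD_jR$ for all $j<r'$. Call an active line \emph{simple} if $o_\ell(R)=1$ for some invariant $R$. We bound the two kinds of lines separately.

\paragraph{Lines that are not simple.}
If $R$ is not invariant, it is coprime to some $\cD_jR$ with $j<r'$. By \eqref{eq:order} and Lemma~\ref{lem:bezout},
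\[
r'\sum_\ell o_\ell(R)\le2(\Delta+r'q)\deg_zR .
\]
If $R$ is invariant, then $R_y\ne0$. Indeed, otherwise $R_x\neq0$, and $R$ cannot divide $\cD_1R=(x-x^q)R_x$. So $R$ and $R_y$ are coprime. Both lie in $\langle u_\ell^{\,o_\ell(R)-1},\zeta_\ell^{r'}\rangle$ when $o_\ell(R)\ge2$. Using $o\le2(o-1)$ for $o\ge2$, Lemma~\ref{lem:bezout} gives
\[
r'\sum_{\ell:\,o_\ell(R)\ge2}o_\ell(R)\le4\Delta\deg_zR .
\]
In both cases, the sum of $o_\ell(R)$ over the active lines that are not simple is at most $4(\Delta/r'+q)\deg_zR$.

By \eqref{eq:order}, a line with $v_\ell(\Qins)\ge M/4$ has $k_\ell\le(4q/M)\sum_Re_R\,o_\ell(R)$. Summing over such lines that are not simple, we get at most
\[
\frac{16q}M\Big(\frac\Delta{r'}+q\Big)\deg_zQ\le\frac{16q^3}{r'}+\frac{16q^3}M .
\]
So these lines are negligible.

\paragraph{Simple lines.}
Say that $R$ \emph{jumps} at $\va$ if $\beta_\va(R)\ge\alpha_\va(R)+r'$.

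\begin{claim}\label{clm:jump}
Suppose that $R$ is invariant and does not jump at $\va$. Then at most $\alpha_\va(R)$ non-vertical lines $\ell$ have $\va$ as an agreement point and have $R$ vanishing on $\Gamma_\ell$.
\end{claim}
\begin{proof}
Put $X=x-a_1$, $Y=y-a_2$, $W=z-f(\va)$, and write $R=\sum_iR_i(X,Y)\,W^{ir'}$. For $R_i\ne0$, let $n_i$ be the lowest degree of a monomial of $R_i$. Then $\alpha_\va(R)=\min_in_i$ and $\beta_\va(R)=\min_i(n_i+ir')$.

By invariance, $\Phi(R)\equiv hR\pmod{t^{r'}}$ for some polynomial $h$, and $h$ is free of $z$ by a comparison of $z$-degrees. As $\Phi$ fixes $W$, we get $\Phi(R_i)\equiv hR_i$ for all $i$. Now $\Phi(X)=(1+t)X-tX^q$, and likewise for $Y$. Comparing the parts of degree $n_i$ in $X,Y$ gives
\[
(1+t)^{n_i}\equiv h(\va,t)\pmod{t^{r'}} .
\]
The element $1+t$ has multiplicative order $r'$ modulo $t^{r'}$. So the $n_i$ are all congruent modulo $r'$.

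Since $R$ does not jump, it follows that $R_0\ne0$ and $n_0=\alpha_\va(R)$. Let $H$ be the homogeneous part of $R_0$ of degree $n_0$. For a line as in the claim, substitute $Y=s_\ell X$ and $z=P_\ell(x)$ into $R$. Then $W$ becomes a multiple of $X$, so the coefficient of $X^{n_0}$ is $H(1,s_\ell)$. This must be zero, which leaves at most $n_0$ slopes.
\end{proof}

For each simple line $\ell$, fix an invariant $R$ with $o_\ell(R)=1$. Let $T$ be the set of agreement points of $\ell$ at which $R$ jumps. Apply Lemma~\ref{lem:zeros} to $R$, with this $T$ and $(j,i)=(1,0)$. Apply it also to $Q/R$, with the empty set and $j=0$, which is possible because $u_\ell\nmid Q$. We obtain
\[
\sum_{\va\in\ell}\alpha_\va(R)+r'|T|\le\wdeg R+q,\qquad\sum_{\va\in\ell}\alpha_\va(Q/R)\le\wdeg(Q/R).
\]
Adding these gives $qA+r'|T|\le\Delta+q$, so $|T|\le2q/r'$. Over all simple lines, this accounts for at most $2q^3/r'$ agreement points.

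By Claim~\ref{clm:jump}, the remaining agreement points of simple lines number at most
\[
\sum_\va\sum_R\alpha_\va(R)\le\sum_\va\alpha_\va(Q)\le q\Delta\le q^2M .
\]
The middle inequality is Lemma~\ref{lem:SZ}, applied to a non-zero coefficient of $Q$ as a polynomial in $z$. So the simple lines are negligible too, and Claim~\ref{clm:ins} is proved.\qed

\section{The bivariate low-degree test}\label{sec:bi}

We now prove Theorem~\ref{thm:bi}. The first step turns short lists into an explainer. Its proof is in Appendix~\ref{app:explainer}.

\begin{lemma}[Explainer]\label{lem:explainer}
Let $L\ge1$ be an integer such that $D:=2^{13}Ld\le q/8$, and let $\Lambda(\va)$, $\va\in\F^2$, be lists of size at most $L$. Let $\cM$ be a set of non-vertical lines, each with at least $q/2$ points $\va$ such that $P_\ell(\va)\in\Lambda(\va)$. If $k(\cM)\ge16Lq^2$, then there are a non-zero $B\in\F[x,y,z]$ with $\wdeg B\le D$ and a subset $\cM'\subseteq\cM$ with $k(\cM')\ge k(\cM)/4$, such that $B$ vanishes on $\Gamma_\ell$ for all $\ell\in\cM'$.
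\end{lemma}

The second step shows that only the linear factors of the explainer matter. The use of Newton iteration here is that of~\cite[Lemma 3.1]{HKSS}.

\begin{lemma}\label{lem:pencil}
Let $R\in\F[x,y,z]$ be irreducible with $n:=\wdeg R\le q$. Suppose $R$ is not a scalar multiple of $z-F(x,y)$ for a degree-$d$ polynomial $F$. Then the set $\cM_R$ of non-vertical lines $\ell$ such that $R$ vanishes on $\Gamma_\ell$ satisfies $k(\cM_R)\le4nq^2$.
\end{lemma}
\begin{proof}
If $R$ does not involve $z$, then $|\cM_R|\le1$. Otherwise, let $R'=R_z$ if this is non-zero, and let $R'$ be a non-zero one of $R_x,R_y$ if not. By Lemma~\ref{lem:bezout}, $R'$ vanishes on $\Gamma_\ell$ for at most $2n^2$ lines of $\cM_R$. These contribute at most $2n^2q\le2nq^2$. Every other line of $\cM_R$ has at most $n$ agreement points with $R'(\va,f(\va))=0$, for a total of at most $nq^2$.

It remains to show that a point $\va$ with $R'(\va,f(\va))\ne0$ is an agreement point of at most $n$ lines of $\cM_R$.

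Suppose first that $R_z=0$. Differentiating $R(x,s_\ell x+c_\ell,P_\ell(x))=0$ shows that $R_x+s_\ell R_y$ is zero at $(\va,f(\va))$. This holds for at most one slope.

Now suppose that $R'=R_z$ and that there are more than $n$ such lines. Let $\phi$ be the power series root of $R$ at $\va$ with constant term $f(\va)$, and let $F$ be its truncation to degree $d$. By the uniqueness in Lemma~\ref{lem:newton}, applied on each of these lines, $\phi|_\ell=P_\ell$, and so $F|_\ell=P_\ell$. The polynomial $R(x,y,F(x,y))$ has degree at most $n$ and is divisible by more than $n$ distinct $u_\ell$. It is therefore zero, and $z-F$ divides $R$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bi}]
Take the lists of Lemma~\ref{lem:main}. They have size at most an integer $L\geq1$ with $Ld=O(\eps_0q)$. Let $\cM$ consist of the lines that are not $\tau$-explained, except for the vertical lines and the exceptional lines of Lemma~\ref{lem:main}. The removed lines have weight $O(\eps_0)$, so it suffices to show that $k(\cM)=O(\tau q^3)$. This is clear if $k(\cM)<16Lq^2$. Otherwise, take $B$ and $\cM'$ from Lemma~\ref{lem:explainer}, where $D=O(\eps_0q)$.

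For each $\ell\in\cM'$, some irreducible factor of $B$ vanishes on $\Gamma_\ell$. The factors covered by Lemma~\ref{lem:pencil} contribute at most $4Dq^2$ to $k(\cM')$. The lines with $k_\ell<2\tau q$ contribute at most $2\tau q^3$.

Each remaining line has $k_\ell\ge2\tau q$ and $P_\ell=F|_\ell$, for one of at most $D$ factors $z-F$ of $B$ with $\deg F\le d$. Fix such an $F$ that accounts for some line, and let $\alpha=\agr_{\F^2}(F)$. Since that line is not $\tau$-explained, $\alpha<\tau$. So each remaining line of $F$ has $(k_\ell-\alpha q)^2\ge k_\ell^2/4\ge\tau qk_\ell/2$. By Lemma~\ref{lem:sample}, the quantities $(k_\ell-\alpha q)^2$ sum to at most $(q^2+q)\alpha q\le2\tau q^3$ over these lines. Hence $F$ contributes at most $4q^2$.

Altogether, $k(\cM)/4\le k(\cM')\le8Dq^2+2\tau q^3=O(\tau q^3)$.
\end{proof}

\subsection{A consequence of Theorem~\ref{thm:bi}}

\begin{corollary}\label{cor:extend}
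Let $\pi$ be a plane in $\F^m$, let $\tau\ge\eps_0$, and let $\tau'>0$. For all but a $C_2\tau/\tau'$ fraction of the lines $\ell\subset\pi$, every member of $\List_{\tau'}(\ell)$ is the restriction of a member of $\List_\tau(\pi)$.
\end{corollary}
\begin{proof}
Form a lines table on $\pi$ by choosing a member of $\List_{\tau'}(\ell)$ that does not extend, whenever there is one. These lines are not $\tau$-explained, and their weight is at least $\tau'$ times their density. Now apply Theorem~\ref{thm:bi}.
\end{proof}

\section{Lifting to $m$-variate low-degree tests}\label{sec:lift}

\subsection{The bootstrapping statements}

Let $m\ge3$ and $\tau\ge\eps_0$. Put $\delta=10^{-3}$, $\tau_1=\kappa\tau$ and $\tau_2=\kappa^2\tau$, where $\kappa$ is a large constant. We may assume that $2\tau_2\le1$, that $q>1/\delta$, and that $q/d$ is large enough for Theorem~\ref{thm:FS}.

A \emph{flag} is a triple $(\va,\ell,\pi)$ of a point, a line and a plane with $\va\in\ell\subset\pi$. It is \emph{good} if the following hold.
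\begin{description}\itemsep0pt
\item[(G1)] Every member of $\List_{\tau_2}(\ell)$ is the restriction of a member of $\List_{2\tau_1}(\pi)$.
\item[(G2)] Every member of $\List_{2\tau_1}(\pi)$ restricts to a member of $\List_{\tau_1}(\ell)$.
\item[(G3)] The members of $\List_{\tau_1}(\ell)$ take distinct values at $\va$.
\end{description}
A point $\va$ is \emph{regular} if at least a $1-\delta$ fraction of the flags at $\va$ are good.

\begin{claim}\label{clm:regular}
At least $3/4$ of the points are regular.
\end{claim}

For $\va\in\F^m$ and $v\in\F$, define the \emph{corrected function} $g_{\va,v}$ as follows. Set $g_{\va,v}(\va)=v$. For $\vb\ne\va$, let $\ell$ be the line through $\va$ and $\vb$. If exactly one member of $\List_{\tau_1}(\ell)$ takes the value $v$ at $\va$, then $g_{\va,v}(\vb)$ is its value at $\vb$. Otherwise $g_{\va,v}(\vb)=0$.

\begin{lemma}\label{lem:corrected}
Let $\va$ be regular. Suppose that for all but a $7\delta$ fraction of the lines $\ell\ni\va$, some member of $\List_{\tau_2}(\ell)$ takes the value $v$ at $\va$. Then $\agr(g_{\va,v})\ge0.96$.
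\end{lemma}

We first deduce the theorem from these two statements.

\subsection{Proof of Theorem~\ref{thm:multi}}

\paragraph{Part 1.} The case $m=2$ is Theorem~\ref{thm:bi}, so let $m\ge3$. Discard a line $\ell_0$ in either of two cases.
\begin{itemize}
\item For more than a $\delta$ fraction of the planes $\pi\supset\ell_0$, the polynomial $P_{\ell_0}$ does not extend to a member of $\List_{2\tau_2}(\pi)$. Averaging Theorem~\ref{thm:bi} over all planes shows that these lines have weight at most $2C_2\tau_2/\delta$.
\item At least half of the points of $\ell_0$ are not regular. By Claim~\ref{clm:regular}, Lemma~\ref{lem:sample} and Chebyshev's inequality, these are at most a $4/q$ fraction of all lines.
\end{itemize}
The discarded lines have weight $O(\tau)$. We show that every other line $\ell_0$ is $\tau$-explained.

For each plane $\pi\supset\ell_0$, fix an extension $F_\pi\in\List_{2\tau_2}(\pi)$ of $P_{\ell_0}$ if there is one. Consider the lines $\ell$ that meet $\ell_0$ in exactly one point. Call such a line \emph{supported} if, for the plane $\pi$ spanned by $\ell$ and $\ell_0$, the polynomial $F_\pi$ exists and $\agr_\ell(F_\pi)\ge\tau_2$.

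In each plane through $\ell_0$, the lines under consideration are $q^2$ of the $q^2+q$ lines. If $F_\pi$ exists, Lemma~\ref{lem:sample} shows that at most a $4/(\tau_2q)\le\delta$ fraction of them are unsupported. So at most a $2\delta$ fraction are unsupported overall. By Markov's inequality, for at least $2/3$ of the points $\va\in\ell_0$, at most a $6\delta$ fraction of the other lines through $\va$ are unsupported. Choose such a point $\va$ that is also regular, and let $v=P_{\ell_0}(\va)$. The hypothesis of Lemma~\ref{lem:corrected} holds, since $\ell_0$ itself is at most a $\delta$ fraction of the lines through $\va$. So some degree-$d$ polynomial $G$ agrees with $g_{\va,v}$ on at least a $0.96$ fraction of $\F^m$.

Pick $\vb\notin\ell_0$ uniformly. Let $\ell$ be the line through $\va$ and $\vb$, and let $\pi$ be the plane spanned by $\ell_0$ and $\vb$. If $\ell$ is supported and (G3) holds for $\va$ and $\ell$, then $g_{\va,v}(\vb)=F_\pi(\vb)$. These two conditions fail with probability at most $6\delta$ and $2\delta$ respectively. Also, $G(\vb)\ne g_{\va,v}(\vb)$ with probability at most $0.05$. So with probability at least $0.9$, the polynomial $F_\pi$ exists and $G(\vb)=F_\pi(\vb)$.

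It follows that, for at least half of the planes $\pi\supset\ell_0$, the polynomials $G$ and $F_\pi$ agree on at least $(q^2-q)/2>dq$ points. For these planes $G|_\pi=F_\pi$, and in particular $G|_{\ell_0}=P_{\ell_0}$. There are at least $q^{m-2}$ planes through $\ell_0$, and they are disjoint outside $\ell_0$. Hence $G$ agrees with $f$ on at least $\frac12q^{m-2}(2\tau_2q^2-q)\ge\tau q^m$ points, and $\ell_0$ is $\tau$-explained.

\paragraph{Part 2.} Apply Part 1 with $\tau=2\eps_0$. If $\List_\tau(\F^m)$ is empty, then $\acc(f,P)=O(\eps_0)$ and we are done. Otherwise let its members be $F_1,\dots,F_n$, with agreements $\alpha_1,\dots,\alpha_n\le\agr(f)$. Then
\begin{align*}
\acc(f,P)&\le O(\eps_0)+\E_\ell\Big[\max_i\agr_\ell(F_i)\Big]\\
&\le O(\eps_0)+\agr(f)+\Big(\sum_i\E_\ell\big[(\agr_\ell(F_i)-\alpha_i)^2\big]\Big)^{1/2}.
\end{align*}
By Lemmas~\ref{lem:sample} and~\ref{lem:johnson}, the last term is at most $\sqrt{\sum_i\alpha_i/q}\le\sqrt{2/q}\le2\eps_0$.\qed

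\subsection{The corrected function (proofs of Claim~\ref{clm:regular} and Lemma~\ref{lem:corrected})}

\begin{proof}[Proof of Claim~\ref{clm:regular}]
Pick a uniform flag, and recall that $q\tau_1^2\ge\kappa^2d$.
\begin{itemize}\itemsep0pt
\item By Corollary~\ref{cor:extend}, (G1) fails with probability at most $2C_2/\kappa$.
\item The list $\List_{2\tau_1}(\pi)$ has at most $1/\tau_1$ members. By Lemma~\ref{lem:sample}, each violates (G2) with probability at most $2/(\tau_1q)$. The total is at most $2/\kappa^2$.
\item The list $\List_{\tau_1}(\ell)$ has at most $2/\tau_1$ members, and any two agree on at most $d$ points. So (G3) fails with probability at most $2d/(q\tau_1^2)\le2/\kappa^2$.
\end{itemize}
For large $\kappa$ the sum is at most $\delta/4$. Markov's inequality gives the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:corrected}]
Call a plane $\pi\ni\va$ \emph{full} if some member of $\List_{2\tau_1}(\pi)$ takes the value $v$ at $\va$, and fix one such member $H_\pi$. By (G1) and the hypothesis, all but an $8\delta$ fraction of the planes through $\va$ are full. If $\pi$ is full and the flag $(\va,\ell,\pi)$ is good, then $g_{\va,v}=H_\pi$ on $\ell$, by (G2) and (G3).

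Define a lines table for $g_{\va,v}$. If a line $\ell'$ avoids $\va$ and spans a full plane $\pi$ with it, assign $H_\pi|_{\ell'}$ to $\ell'$. Assign $0$ to all other lines. The test picks a line through $\va$ with probability at most $1/q$. Otherwise it picks a line $\ell'$ avoiding $\va$ and a point $\vb\in\ell'$. By symmetry, the line through $\va$ and $\vb$ and the plane spanned by $\va$ and $\ell'$ form a uniform flag at $\va$. The test accepts if this plane is full and the flag is good. So it rejects with probability at most $1/q+8\delta+\delta<0.01$, and Theorem~\ref{thm:FS} applies.
\end{proof}

{\small
\begin{thebibliography}{99}\itemsep0pt
\bibitem{ALMSS} S.~Arora, C.~Lund, R.~Motwani, M.~Sudan and M.~Szegedy. Proof verification and the hardness of approximation problems. \emph{J.~ACM} 45(3), 1998.
\bibitem{AS} S.~Arora and M.~Sudan. Improved low-degree testing and its applications. \emph{Combinatorica} 23(3), 2003.
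\bibitem{BR} A.~Bhangale and S.~Richelson. Plane vs.\ plane low degree test. ECCC TR25-126, 2025.
\bibitem{BCPZZ} J.~Brakensiek, Y.~Chen, A.~Putterman, Z.~Zhang and K.~Z.~Zheng. Algorithmic list decoding of Reed-Solomon codes up to capacity. arXiv:2609.08005, 2026.
\bibitem{DKTZ} Q.~Dao, S.~D.~Kominers, J.~Thaler and K.~Z.~Zheng. Cube-root soundness is optimal for the line-versus-point test. ECCC TR26-147, revision 6, November 2026. First version: Kominers, Thaler and Zheng, Improved soundness for the line-versus-point test, July 2026.
\bibitem{DKSS} Z.~Dvir, S.~Kopparty, S.~Saraf and M.~Sudan. Extensions to the method of multiplicities, with applications to Kakeya sets and mergers. \emph{SIAM J.~Comput.} 42(6), 2013.
\bibitem{Dys} F.~J.~Dyson. The approximation to algebraic numbers by rationals. \emph{Acta Math.} 79, 1947.
\bibitem{FS} K.~Friedl and M.~Sudan. Some improvements to total degree tests. ISTCS 1995.
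\bibitem{GS} V.~Guruswami and M.~Sudan. Improved decoding of Reed-Solomon and algebraic-geometry codes. \emph{IEEE Trans.\ Inform.\ Theory} 45(6), 1999.
\bibitem{GK} L.~Guth and N.~H.~Katz. Algebraic methods in discrete analogs of the Kakeya problem. \emph{Adv.\ Math.} 225(5), 2010.
\bibitem{HKKSS} P.~Harsha, S.~Kopparty, M.~Kumar, R.~Saptharishi and M.~Sudan. On derandomizing the line-point low-degree test. arXiv:2611.09183, 2026.
\bibitem{HKSS} P.~Harsha, M.~Kumar, R.~Saptharishi and M.~Sudan. An improved line-point low-degree test. FOCS 2024; arXiv:2311.12752.
\bibitem{Lew} M.~Lewko. A Szemer\'edi-Trotter theorem in arbitrary fields. arXiv:2609.27023, 2026.
\bibitem{MZ} D.~Minzer and K.~Zheng. Approaching the soundness barrier: a near optimal analysis of the cube versus cube test. SODA 2023; arXiv:2211.09341.
\bibitem{PSTX} T.~Pham, C.-Y.~Shen, D.~T.~Tran and B.~Xue. Distance conjectures via incidence theorems. arXiv:2610.01795, 2026.
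\bibitem{PS} A.~Polishchuk and D.~Spielman. Nearly-linear size holographic proofs. STOC 1994.
\bibitem{RazS} R.~Raz and S.~Safra. A sub-constant error-probability low-degree test, and a sub-constant error-probability PCP characterization of NP. STOC 1997.
\bibitem{RS96} R.~Rubinfeld and M.~Sudan. Robust characterizations of polynomials with applications to program testing. \emph{SIAM J.~Comput.} 25(2), 1996.
\bibitem{Ste} S.~A.~Stepanov. On the number of points of a hyperelliptic curve over a finite prime field. \emph{Izv.\ Akad.\ Nauk SSSR Ser.\ Mat.} 33, 1969.
\bibitem{STV} M.~Sudan, L.~Trevisan and S.~Vadhan. Pseudorandom generators without the XOR lemma. \emph{J.~Comput.\ Syst.\ Sci.} 62(2), 2001.
\end{thebibliography}}

\appendix

\section{A Guth-Katz style interpolation}\label{app:explainer}

\begin{proof}[Proof of Lemma~\ref{lem:explainer}]
Let $\omega$ be the distribution on $\cM$ with $\omega(\ell)=k_\ell/k(\cM)$, and put $\eta=1/(8Lq)$. The hypothesis on $k(\cM)$ gives $\omega(\ell)\le\eta/2$ for every line.

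A \emph{list point} is a pair $(\va,v)$ with $v\in\Lambda(\va)$. Call it \emph{heavy} if the lines whose curves contain it have $\omega$-measure at least $\eta$, and \emph{light} otherwise. For $\ell\sim\omega$, the expected number of light points on $\Gamma_\ell$ is at most $Lq^2\eta=q/8$. So with probability at least $1/2$, the curve $\Gamma_\ell$ has at most $q/4$ light points, and hence at least $q/4$ heavy points. Call such a line \emph{heavy} as well.

Sample $N=256L(D+1)$ lines independently from $\omega$. Vanishing on one curve imposes at most $D+1$ linear conditions on a polynomial with $\wdeg\le D$. Since
\[
N(D+1)\le2^{10}LD^2=\frac{D^3}{8d}<\frac{D^3}{6d},
\]
some non-zero $B$ with $\wdeg B\le D$ vanishes on all the sampled curves.

Fix a heavy line $\ell$ and reveal the samples one at a time. Say that a heavy point of $\Gamma_\ell$ is \emph{hit} once it lies on a sampled curve. While at most $D\le q/8$ points are hit, at least $q/8$ heavy points are not. Each of them lies on the curves of lines other than $\ell$ of total measure at least $\eta/2$. These sets of lines are disjoint, because two lines share at most one point. So the next sample hits a new point with probability at least $q\eta/16=1/(128L)$.

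The expected number of samples needed to hit $D+1$ points is therefore at most $N/2$. By Markov's inequality, $N$ samples suffice with probability at least $1/2$. In that case $B^\ell_{0,0}$ has more than $D$ roots, so $B$ vanishes on $\Gamma_\ell$. Hence the set $\cM'$ of lines of $\cM$ on whose curves $B$ vanishes has expected $\omega$-measure at least $1/4$. Some outcome attains this bound.
\end{proof}

\section{Limits of the test}\label{app:lower}

Both examples are of a standard kind: the first is a fluctuation argument, and the second uses the norm from $\F_{p^2}$ to $\F_p$.

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
For the first part, let $f\colon\F^m\to\{0,1\}$ be uniformly random, and let $P_\ell$ be the majority value of $f$ on $\ell$. A sum $S_n$ of $n$ independent signs has $\E S_n^2=n$ and $\E S_n^4\le3n^2$. By H\"older's inequality, $\sqrt{n/3}\le\E|S_n|\le\sqrt n$. Hence
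\[
\E\acc(f,P)\ge\frac12+\frac1{2\sqrt{3q}} .
\]
A non-constant degree-$d$ polynomial takes a value in $\{0,1\}$ on at most a $2d/q\le1/2$ fraction of the points. So $\agr(f)$ is attained by the global majority value, and $\E\agr(f)\le\frac12+\frac1{2q}$. For $q\ge12$, the two expectations differ by at least $1/(4\sqrt{3q})\ge1/(7\sqrt q)$. Some $f$ attains this difference.

For the second part, let $f(x,y)=x^py$. It is linear on vertical lines. On a line $y=c$, it agrees with $cx$ for all $x\in\F_p$. On a line $y=s(x+c)$ with $s\ne0$, we have
\[
f=s(x+c)^{p+1}-sc^p(x+c).
\]
This agrees with $s-sc^p(x+c)$ at the $p+1$ points where $(x+c)^{p+1}=1$. So some lines table is accepted with probability at least $p/q=1/\sqrt q$.

On the other hand, the equation $x^py=c_1x+c_2y+c_3$ determines $y$ for every $x$ except the one with $x^p=c_2$. It therefore has at most $2q$ solutions, and $\agr(f)\le2/q$.
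\end{proof}

\end{document}
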